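# Efimov's problem is independent of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model of ZFC in which every infinite compact Hausdorff space contains a nontrivial convergent sequence or a copy of βω. Together with the known consistent counterexamples, this shows that Efimov's problem is independent of ZFC. We also prove the independence of Haydon's problem on convergent sequences in weakly Radon–Nikodým compacta.

## 1. Introduction

An *Efimov space* is an infinite compact Hausdorff space containing neither a nontrivial convergent sequence nor a copy of βω. Efimov asked in 1969 whether one exists; see [Ha]. Examples are known:

- under CH, and under $\mathfrak s=\aleph_1$ with $2^{\aleph_0}=2^{\aleph_1}$ (Fedorchuk; see [Ha]);
- if $\operatorname{cof}([\mathfrak s]^{\aleph_0})=\mathfrak s$ and $2^{\mathfrak s}<2^{\mathfrak c}$ (Dow [D]);
- if $\mathfrak b=\mathfrak c$ (Dow and Shelah [DS]).

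The 2026 paper [KK] gives a further consistent example and records that none is known in ZFC. No model without Efimov spaces was known.

**Theorem A.** *If ZFC is consistent, then so is ZFC + $\mathfrak c=\aleph_3$ + "there is no Efimov space".*

A compact space is *weakly Radon–Nikodým* (WRN) if it embeds weak\* into the dual of a Banach space not containing $\ell_1$. Haydon asked whether every infinite WRN compactum contains a nontrivial convergent sequence. Avilés, Martínez-Cervantes and Plebanek [AMP] proved this for Stone spaces of uniformly WRN algebras.

**Theorem B.** *Under CH there is an infinite WRN compactum without nontrivial convergent sequences. In the model of Theorem A there is none.*

Our CH construction draws on the dichotomy of Glasner and Megrelishvili [GM, Theorems 5.5 and 6.5]. The coordinates of a binary subshift either include an infinite independent family, or every infinite set of them has an infinite subset with countable projection. For Theorem B we build a space on the countable side of this dichotomy. For Theorem A we force every infinite compactum without convergent sequences to carry an independent family of size $\mathfrak c$.

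**Outline.** We build an ultrafilter generated by a tower of length $\omega_3$, while preserving an unbounded scale of $\omega_2$ interval partitions. At each stage of cofinality $\omega_2$ we also add infinite sets $X_\eta$, for $\eta<\omega_2$. A set that meets infinitely many suitable $X_\eta$ substantially must meet all earlier sets of a certain kind (Lemma 14). A compactum without convergent sequences provides disjoint pairs of such sets, and pressing down makes these pairs independent.

The strategy of diagonalizing ultrafilters while preserving an unbounded family comes from work of Shelah, Blass–Shelah [BS] and Fischer–Steprāns [FS]. The words below are modelled on Schreier families.

We use standard facts about finite support ccc iterations, the consistency of $\mathfrak p=\mathfrak c=\aleph_2$, and the following theorem of Shelah [Sh, Chapter III].

**Club guessing.** *For the ordinals $\sigma<\omega_2$ of cofinality ω there are strictly increasing cofinal sequences $(\eta^\sigma_n)_{n<\omega}$ such that every club of $\omega_2$ contains one of these sequences.*

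The same sequences work in ccc extensions, where every club contains a ground model club.

## 2. Words

"Increasing" means strictly increasing, "almost all" means all but finitely many, and "far out" means above a sufficiently large integer.

We shall choose infinite sets $D_\rho\subseteq\omega$ containing 0, for $\rho<\omega_2$. A *ρ-block* is an interval $[a,b)$ between consecutive elements of $D_\rho$. Let $I_\rho(k)$ be the ρ-block containing $k$, and let $u_\rho(k)=\min I_\rho(k)$. For increasing $g:\omega\to\omega$ put
$$G_\rho(g)=\{k: g(k)\in I_\rho(k)\}.$$
We require the following, where Γ is an increasing function specified in Lemma 2.

**(B)** $D_{\rho+1}\subseteq D_\rho$, and each $(\rho+1)$-block contains at least two ρ-blocks. If $\eta<\rho$, then $D_\rho\subseteq^*D_\eta$. Every block $I$ satisfies $\max I\ge\Gamma(\min I)>\min I$.

A *letter* is a pair $(k,I)$, where $I$ is a finite interval and $k\in I$ is its *point*. The letter and its point are *plain* if $I=\{k\}$. A *word* is a finite, possibly empty, set of letters with disjoint intervals. A word is *from* $V$ if its points belong to $V$. It *lies in* $J$ if its intervals are subsets of $J$. Write $s<t$ if all intervals of $s$ precede all intervals of $t$.

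A *scheme* is a sequence $S(0)\subseteq S(1)\subseteq\cdots$ of finite subsets of $\omega_2$, whose elements are its *levels*. Unions and intersections are taken termwise. Write $S\le^*S'$, and call $S'$ a *bound* of $S$, if $S(m)\subseteq S'(m)$ for almost all $m$. A scheme is *nested from $n$ on* if, for all $m\ge n$ and $\eta<\zeta$ in $S(m)$,
$$m\in D_\zeta\ \Longrightarrow\ m\in D_{\eta+1}.$$
In that case, for $\eta<\zeta$ in $S(n)$, each ζ-block above $n$ is a union of $(\eta+1)$-blocks.

For $n\ge1$ define *$(S,n)$-words*, with *parameter* $n$, recursively.

- If $S(n)=\emptyset$, they are the words consisting of one plain letter above $n$.
- If $\eta=\max S(n)$, they are the words $c_0\cup\dots\cup c_n$ of the following form. There are η-blocks $n<I_0<\dots<I_n$ inside one $(\eta+1)$-block. The piece $c_0$ consists of one letter $(k,I_0)$. For $j\ge1$, the piece $c_j$ is an $(S\cap\eta,\max I_{j-1})$-word lying in $I_j$.

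Moving points within their intervals preserves $(S,n)$-words. The last letter of such a word is plain. The next three proofs are by induction on $\max S(n)$, with the empty case first.

**Lemma 1.** *Suppose $1\le m\le n$ and $S_0(x)\subseteq S(x)$ for $x\ge n$. Then every $(S,n)$-word contains an $(S_0,m)$-word.*

*Proof.* The empty case is trivial. Let $\eta=\max S(n)$. If $\eta\in S_0(m)$, keep $c_0$ and apply induction to $c_1,\dots,c_m$. Otherwise the $(S_0,m)$-words are the $(S_0\cap\eta,m)$-words, and we apply induction to $c_1$. ∎

**Lemma 2.** *There are functions $R$ and Γ, independent of the sets $D_\rho$, with the following property. In Lemma 1, suppose also that $S$ is nested from $n$ on. Colour the $(S_0,m)$-words with $r$ colours, and let $c$ be an $(S,R(n,r))$-word. Then there is an $(S,n)$-word $c'$ from the plain points of $c$ such that all $(S_0,m)$-words from the points of $c'$ have one colour. Moreover, $c'$ lies in every interval in which $c$ lies.*

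*Proof.* Take an even $R=R(n,r)\ge\max(n,r)$ such that, for $1\le i\le n+1$, every $r$-colouring of the $i$-subsets of $\{2,4,\dots,R\}$ has a homogeneous set of size $n+1$.

If $S(n)=\emptyset$, take one plain letter. Otherwise let $\eta=\max S(n)$. By Lemma 1 we may assume that $c$ is an $(S\cap(\eta+1),R)$-word, with blocks $I_0,\dots,I_R$. For even $j\ge2$ put $b_j=\max I_{j-2}>R$. The piece $c_j$ has parameter at least $\Gamma(b_j)$.

We apply the induction hypothesis to $c_j$ at most $b_j+1$ times in succession, ending with an $(S\cap\eta,b_j)$-word $c'_j$ with point set $B_j$. The number of colours will be bounded by a function of $b_j$ alone. Thus one sufficiently fast Γ allows all these applications.

*Case 1: $\eta\notin S_0(m)$.* Make each $B_j$ homogeneous. By nestedness, an $(S_0,m)$-word from $\bigcup B_j$ is from a single $B_j$. So its colour depends only on $j$.

*Case 2: $\eta\in S_0(m)$.* Choose the $B_j$ from right to left, maintaining this statement: if $y$ is a word lying in $[0,b_j]$ and $J$ is a set of even indices $\ge j$, then all $(S_0,m)$-words $y\cup z$, where $z$ is from $\bigcup_{i\in J}B_i$ and has a point in each of these sets, have one colour.

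At step $j$, a possible piece $x$ in $I_j$ has one of $b_j+1$ kinds. It is a letter $(k,I_j)$, or an $(S_0\cap\eta,m')$-word with $1\le m'\le b_j$. Its *profile* assigns to each word $y$ lying in $[0,b_j]$ and each set $J$ of later even indices the common colour of the corresponding words $y\cup x\cup z$, or a dummy value if there are none. The number of profiles is bounded in terms of $b_j$.

Use induction to make the profile constant on each kind of piece from $B_j$. For the first kind this is a colouring of points, to which the empty scheme applies. Since $y$ determines the kind of the next piece, the statement is maintained. At the end, the colour of a word from $\bigcup B_j$ depends only on its set of $m+1$ indices.

In either case choose $n+1$ homogeneous indices. Use one point of the first $B_j$, with interval $I_j$, as the initial letter. For the other indices use subwords of $c'_j$ given by Lemma 1. ∎

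**Lemma 3.** *Let $S\cup\{\delta\}$ be nested from $n$ on, and let $z$ be an $(S,n)$-word. Suppose that every δ-block $J$ containing a point of $z$ has $\min J\ge n$, and that an $(S\cap\delta,\min J)$-word from $V$ lies in each such $J$. Then there is an $(S,n)$-word from $V$.*

*Proof.* We obtain a word lying in every interval that is a union of δ-blocks and in which $z$ lies. If $S(n)\subseteq\delta$, use Lemma 1. Otherwise the blocks $I_j$ of $z$ are unions of δ-blocks. Move the point of the initial letter to a point of $V$ in the same δ-block, and apply induction to the other pieces. ∎

## 3. The ground model

Assume $\mathfrak p=\mathfrak c=\aleph_2$. Put $D(S)=\{m: m\in D_{\eta+1}\text{ for all }\eta\in S(m)\}$.

**Lemma 4.** *There are sets $D_\rho$ satisfying (B) and a ⊆-chain of families $\mathcal S_\rho$, for $\rho<\omega_2$. Each $\mathcal S_\rho$ consists of at most $\aleph_1$ eventually nested schemes with levels below ρ, and:*

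- *(a) $\emptyset\in\mathcal S_0$, and $S\cup\{\rho\}\in\mathcal S_{\rho+1}$ for $S\in\mathcal S_\rho$. Countable subsets of $\mathcal S_\rho$ have bounds in $\mathcal S_\rho$.*
- *(b) If $S\in\mathcal S_\rho$ and $\eta<\rho$, then $S\cap\eta$ has a bound in $\mathcal S_\eta$.*
- *(c) If $S\in\mathcal S_\rho$, then $D_\rho\subseteq^*D(S)$, and an $(S,\min J)$-word lies in almost every ρ-block $J$.*
- *(d) For every increasing $g$ there is ρ for which the words in (c) can be taken from $G_\rho(g)$.*

*Proof.* List the increasing functions as $g_\eta$, $\eta<\omega_2$. Start with $\mathcal S_0=\{\emptyset\}$ and a sparse $D_0$.

*Successors.* Put $\mathcal S_{\eta+1}=\{S,\,S\cup\{\eta\}:S\in\mathcal S_\eta\}$. These schemes are eventually nested by (c). Choose a sparse $D_{\eta+1}\subseteq D_\eta$ such that each block $[a,b)$ contains at least $a+2$ η-blocks, and $g_\eta(k)<b$ for $k$ in the first $a+2$ of them. Induction and Lemma 1 give the words in (c) inside those η-blocks. This also gives (d) for $g_\eta$.

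*Limits.* If $\operatorname{cf}\rho=\omega_1$, let $\mathcal S_\rho$ be the union of the earlier families. If $\operatorname{cf}\rho=\omega$, call a scheme with levels below ρ *acceptable* if it is eventually nested, satisfies (b), and has $D(S)$ infinite. Earlier schemes are acceptable. We need two observations.

First, if $S$ is acceptable and $S'\in\mathcal S_\eta$ with $\eta<\rho$, then $S\cup S'$ is acceptable. If all levels of $S$ are below η, the union has a bound in $\mathcal S_\eta$. Otherwise take a level $\zeta\ge\eta$ of $S$, and a bound $S''\in\mathcal S_\zeta$ of $(S\cap\zeta)\cup S'$. Nestedness of the union follows from that of $S$ and $S''$ together with $D_\zeta\subseteq^*D(S'')$. Also $D(S)\subseteq^*D_\zeta\subseteq^*D(S')$, and (b) follows from (a) at earlier stages.

Second, a chain $S_0\le^*S_1\le^*\cdots$ of acceptable schemes has an acceptable bound. Take $\rho_j$ cofinal in ρ, and $T_j\in\mathcal S_{\rho_j}$ bounding all $S_i\cap\rho_j$. Let $S$ be empty below $m_0$ and equal to $S_i$ on $[m_i,m_{i+1})$. Choose the $m_i$ so that this interval meets $D(S_i)$ and, from $m_i$ on, $S_i$ is nested and satisfies $S_j\subseteq S_i$ and $S_i\cap\rho_j\subseteq T_j$ for $j\le i$.

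These observations give a $\le^*$-chain of length $\omega_1$ of acceptable schemes bounding all earlier schemes. Add it to the earlier families to form $\mathcal S_\rho$.

For either cofinality, $(S,n)$-words exist for all $S\in\mathcal S_\rho$ and $n\ge1$. Indeed, with $\eta=\max S(n)$, apply (b), then (c) at $\eta+1$, then Lemma 1. The sets $D(S)$ have infinite finite intersections. Since $\mathfrak b\ge\mathfrak p>\aleph_1$, a sufficiently sparse pseudo-intersection $D_\rho$ satisfies (B) and (c). ∎

Fix these objects and put $\mathcal S=\bigcup_\rho\mathcal S_\rho$. All later models are ccc extensions of this one, so (a) remains true in them.

A *type* is a pair $(S,n)$ with $S\in\mathcal S$ and $n\ge1$. By Lemma 1, types are directed: given finitely many, there is a type whose words contain words of all the given types.

Call $V\subseteq\omega$ *rich* if there are words of every type from $V$. There are then also $(S,n)$-words from $V$ whenever $S$ has a bound in $\mathcal S$. Richness is absolute and unaffected by finite changes, and ω is rich. Lemmas 1 and 3, applied far out, give:

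**(∗)** Let $Z$ be rich, $S\in\mathcal S$ and $S\cap\delta\le^*S'$. If an $(S',\min J)$-word from $V$ lies in almost every δ-block $J$ meeting $Z$, then there are $(S,n)$-words from $V$ for all $n$.

By (d) and (∗), the ground model satisfies the statement we shall preserve:

**(T)** For every increasing $g$, some $G_\delta(g)$ is rich.

The same then holds for all larger δ.

**Lemma 5.** *Assume (T). If $W$ is rich and $g$ is increasing, then some $W\cap G_\delta(g)$ is rich.*

*Proof.* For $S'\in\mathcal S$ choose an increasing $h_{S'}$ such that an $(S',k)$-word from $W$ lies in $[k,h_{S'}(k)]$ for all $k\ge1$. Choose δ of cofinality $\omega_1$ such that $G_\delta(g\circ h_{S'})$ is rich for all $S'\in\bigcup_{\rho<\delta}\mathcal S_\rho$. For $S\in\mathcal S$, the scheme $S\cap\delta$ has such a bound $S'$. Apply (∗) with $Z=G_\delta(g\circ h_{S'})$. ∎

**Lemma 6.** *Given a rich $W$ and a 2-colouring of the words of one type, some countable poset adds a rich homogeneous subset of $W$.*

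*Proof.* By Lemma 2 there are words of every type from $W$ whose point sets are homogeneous. By directedness, one colour $i$ works for all types. Force with the finite $i$-homogeneous subsets of $W$, ordered by end-extension. Each coloured word lies in one block of a fixed partition. So a condition can be extended by any finite $i$-homogeneous subset of $W$ far out, and the generic set is rich. ∎

**Lemma 7.** *(T) is preserved by ccc posets of size at most $\aleph_1$, and at limits of finite support ccc iterations.*

*Proof.* Let $\dot g$ name an increasing function. Call δ *bad for $p$* if, for some type, $p$ forces that no word of that type is from $G_\delta(\dot g)$. In a model of (T), the ordinals bad for $p$ are bounded. To see this, decide $\dot g$ along a descending sequence below $p$, and apply (T) to the resulting function.

If $\dot g$ violates (T) in the extension, then every δ is bad for some $p_\delta$ in the generic filter. For a poset of size at most $\aleph_1$, unboundedly many $p_\delta$ coincide, a contradiction. At a limit of cofinality ω, unboundedly many $p_\delta$ belong to one initial stage. In that intermediate model these δ are bad for the trivial condition of the quotient, again a contradiction. Other limits add no reals. ∎

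## 4. The main forcing

Call a filter $\mathcal V$ *good* if it is generated by a $\subseteq^*$-decreasing sequence of rich sets whose length has uncountable cofinality, and:

- **(U1)** every 2-colouring of the words of one type has a homogeneous set in $\mathcal V$;
- **(U2)** for every increasing $g$, some $G_\delta(g)$ belongs to $\mathcal V$.

By (U1) for the empty scheme, $\mathcal V$ is an ultrafilter. It is a P-point. In this section fix a good $\mathcal V$ with generating sequence $(U_\lambda)_{\lambda<\omega_2}$.

### Cells

The definitions in this subsection are made in the ground model. Fix club guessing sequences $(\eta^\sigma_n)$. Let $\Pi^\sigma_n$ consist of the $\eta^\sigma_n$-blocks that are properly contained in a σ-block and are contained in no $\eta^\sigma_j$-block with $j<n$. By (B), it contains almost all $\eta^\sigma_n$-blocks. For fixed σ these families are disjoint. Comparing ρ with some $\eta^\sigma_j\ge\rho$ gives:

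**(L)** If $\rho<\sigma$, only finitely many of the families $\Pi^\sigma_n$ have a member contained in a ρ-block.

A *pair* is $(\sigma,\lambda)$, where $\operatorname{cf}\sigma=\omega$, λ is a limit ordinal and $\sigma\le\lambda<\omega_2$. Write $\mu=\lambda+\omega$. Fix $S^\lambda\in\mathcal S$ whose levels include $[\lambda,\mu)$. For a μ-block $K$ put
$$L_\lambda(K)=\{\rho\in[\lambda,\mu)\cap S^\lambda(u_{\mu+1}(\min K)) : K\text{ is a union of }(\rho+1)\text{-blocks}\}.$$
Then $|L_\lambda(K)|\to\infty$ as $\min K\to\infty$.

For $\rho\in L_\lambda(K)$, the *cell* $C_{\sigma,\lambda}(K,\rho)$ consists of the intervals $I\subseteq K$ such that $I\in\Pi^\sigma_n$ for some $n$ with
$$u_{\rho+1}(\min I)\le n<u_\rho(\min I).$$
The cells of one pair are disjoint, and the number $n$ satisfies
$$u_\mu(\min I)\le n<u_\lambda(\min I).\tag{1}$$

**Lemma 8.** *Fix finitely many pairs and a finite $A\subseteq\omega_2$. Far out, an interval belongs to at most one cell of these pairs. If it belongs to one, it is not a ζ-block for any $\zeta\in A$.*

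*Proof.* For equal σ and different λ, the ranges in (1) are disjoint far out. By (1) and (L), for fixed $\rho<\sigma$, a far-out interval in a cell of $(\sigma,\lambda)$ is not contained in a ρ-block. It is properly contained in a σ-block. These two facts handle different σ and the second assertion. ∎

### Large families

A *promise* is a triple $(\sigma,\lambda,w)$, where $(\sigma,\lambda)$ is a pair and $w\subseteq U_\lambda$. A set $t$ of letters *obeys it at the μ-block $K$* if $L_\lambda(K)=\emptyset$, or if some $\rho\in L_\lambda(K)$ satisfies
$$(k,I)\in t,\quad I\in C_{\sigma,\lambda}(K,\rho),\quad I\cap w\ne\emptyset\quad\Longrightarrow\quad k\in w.$$
It *obeys* the promise if it does so at every $K$.

A *demand* $d=(E,A,r)$ consists of a finite set $E$ of pairs, a finite $A\subseteq\omega_2$, and $r<\omega$. Write $t\preceq_A c$ if $t$ arises from $c$ by deleting letters and moving points within their intervals, without moving any letter whose interval is a ζ-block with $\zeta\in A$.

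A word $c$ *$d$-wins* a family $P$ of words if, for every list of at most $r$ promises with pairs in $E$, some $t\in P$ with $t\preceq_A c$ obeys them all. Words containing a winning word also win.

Call $P$ *large* if for every demand $d$ there are a type and a set $V\in\mathcal V$ such that all words of that type from $V$ $d$-win $P$. The family $\{\emptyset\}$ is large and the empty family is not. If $P$ is large, so is $\{t\in P:s<t\}$ for every word $s$, by increasing the parameter of the type.

**Lemma 9.** *Let types $(S_k,n_k)$, sets $V_k\in\mathcal V$ and a function $g:\omega\to\omega$ be given. For all sufficiently large η there are $S^*\in\mathcal S_\eta$ and $V^*\in\mathcal V$ such that, for each $k\in V^*$:*

- *$g(k)\le\max I_\eta(k)$;*
- *every $(S^*,\max I_\eta(k))$-word from $V^*$ contains an $(S_k,n_k)$-word from $V_k$.*

*Proof.* Take $S^*\in\mathcal S$ bounding all $S_k$, and $V\in\mathcal V$ almost contained in all $V_k$. Choose an increasing $h$ such that $h(k)\ge\max(g(k),n_k)$, $V\setminus h(k)\subseteq V_k$, and $S_k(x)\subseteq S^*(x)$ for $x\ge h(k)$. Put $V^*=V\cap G_\eta(h)$, and use (U2) and Lemma 1. ∎

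**Lemma 10.**

1. *If $P\cup P'$ is large, then $P$ or $P'$ is large.*
2. *If $P$ and all $P_t$, $t\in P$, are large, then so is $\{t\cup t':t\in P,\ t'\in P_t,\ t<t'\}$.*

*Proof.* (1) Suppose $d=(E,A,r)$ and $d'=(E',A',r')$ witness that $P$ and $P'$ are not large. Take a type and a set $V$ for $P\cup P'$ and the demand $(E\cup E',A\cup A',r+r')$. By (U1), we can shrink $V$ so that no word of this type from $V$ $d$-wins $P$ or $d'$-wins $P'$. Since $V$ is rich, there is such a word. The union of its two losing lists gives a contradiction.

(2) Fix $d$. Choose $(S_k,n_k)$ and $V_k$ that work for $P$ and for all $P_t$ with $t$ lying in $[0,k]$. Apply Lemma 9 with η above $\lambda+\omega$ for all λ occurring in $d$.

Let $c_0\cup c_1\cup c_2$ be an $(S^*\cup\{\eta\},2)$-word from a far-out part of $V^*$, and fix a list of promises. Then $c_1$ supplies an obeying $t\in P$. By Lemma 9 at the last point of $c_1$, the piece $c_2$ supplies an obeying $t'\in P_t$. No relevant μ-block meets both pieces, so $t\cup t'$ obeys the list. ∎

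### The poset

By Lemma 10, the formula
$$\overline H=\bigl\{s:\{t: s<t,\ s\cup t\in H\}\text{ is large}\bigr\}$$
defines a topological closure operator on the countable set of words.

Let $\mathbb Q$ consist of all $(s,T)$ with $T$ open and $s\in T$. We call $s$ the *stem*. Put $(s',T')\le(s,T)$ if $T'\subseteq T$ and $s'=s\cup t$ for some $t>s$. Conditions with the same stem are compatible, so $\mathbb Q$ is σ-centred. We use two facts.

**(Q1)** If $P$ is large and $(s,T)\in\mathbb Q$, some $t\in P$ satisfies $s<t$ and $s\cup t\in T$. This holds because $T$ is open.

**(Q2)** Let $\mathcal D$ be dense and $q=(s,T)$. The family of $t>s$ such that $s\cup t$ is the stem of a member of $\mathcal D$ below $q$ is large. Otherwise, with $H$ the set of these stems, $(s,T\setminus\overline H)$ would be a condition with no extension in $\mathcal D$.

Let $\mathbf x$ be the union of the stems in the generic filter. Let $W$ be its set of plain points, and put
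$$X_\eta=\{k:(k,I_\eta(k))\in\mathbf x\}.$$

**Lemma 11.**

1. *For each $V\in\mathcal V$, almost all intervals of $\mathbf x$ meet $V$. In particular, $W\subseteq^*V$.*
2. *$\mathbf x$ obeys each promise at almost every $K$.*
3. *$W$ is rich, and every $X_\eta$ is infinite.*

*Proof.* (1) The family of words having an interval disjoint from $V$ is not large, since no word from $V$ wins it. So for each $s$, the set of $s\cup t$ with $t>s$ and all intervals of $t$ meeting $V$ is open. Intersect any condition with this set.

(2) The set of $s\cup t$ with $t>s$ obeying the promise is also open. Indeed, every large family has obeying members arbitrarily far out, and appending a sufficiently far one preserves obedience.

(3) Fix a type. The family of words whose plain points include the points of a word of that type is large: use Lemma 2 and delete all nonplain letters. The family of one-letter words whose interval is an η-block is also large: use the initial letter of a far-out $(\{\eta\},1)$-word. A single letter obeys promises wherever $|L_\lambda(K)|\ge2$. Now apply (Q1). ∎

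**Proposition 12.** *$\mathbb Q$ forces (T).*

*Proof.* Let $\dot g$ name an increasing function.

**Preparation.** A *datum* consists of a word $s$, a scheme $S^\circ\in\mathcal S$, a demand $(E_0,A_0,r)$, and a finite set Σ of ordinals of cofinality ω below $\omega_2$. Fix a datum and put
$$A_k^+=A_0\cup\{\eta^\sigma_n:\sigma\in\Sigma,\ n\le k\},\qquad d_k=(E_0,A_k^+,r).$$
Choose an increasing $h$ such that an $(S^\circ,k)$-word lies in $[k,h(k)]$ for every $k\ge1$.

By (Q2), for each condition $q$ and each $k$ there is a large family $P(q,k)$ with the following property. For $t\in P(q,k)$ we can fix $q[k,t]\le q$ that decides $\dot g(h(k))$ and whose stem is the stem of $q$ followed by $t$.

Let $q_0=(s,\text{all words})$. A *run* is a finite sequence $(k_i,t_i)$ with increasing $k_i$, where $t_i\in P(q_i,k_i)$ and $q_{i+1}=q_i[k_i,t_i]$. It is *below $k$* if all $k_i\le k$ and all $t_i$ lie in $[0,k]$. There are finitely many runs below $k$.

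Let $g^*(k)$ bound the values $\dot g(h(k_i))$ decided in these runs. Choose a type $(S_k,n_k)$ and $V_k\in\mathcal V$ whose words $d_k$-win $P(q,k)$ for every $q$ reached by these runs. Apply Lemma 9 to these objects and $g^*$, obtaining η, $S^*$ and $V^*$.

Choose δ of cofinality $\omega_1$ such that $\eta<\delta$ and $U_\delta\subseteq^*V^*$ for every datum whose ordinals are below δ and whose scheme belongs to $\bigcup_{\rho<\delta}\mathcal S_\rho$. This is possible because there are at most $\aleph_1$ such data for each δ. We show that $G_\delta(\dot g)$ is forced to be rich.

Fix a word $s$ and $S\in\mathcal S$. Take a bound $S^\circ\in\bigcup_{\rho<\delta}\mathcal S_\rho$ of $S\cap\delta$. Let $n$ be so large that, from $n$ on, $S\cup\{\delta\}$ is nested and $S\cap\delta\subseteq S^\circ$. Let $P$ consist of the $t>s$ such that some condition with stem $s\cup t$ forces the existence of an $(S,n)$-word from $G_\delta(\dot g)$. By (Q1), it suffices to show that $P$ is large.

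Fix a demand $d=(E,A,r)$. Call its pairs with $\lambda<\delta$ *inner* and the others *outer*. Form the datum consisting of $s$, $S^\circ$, the set $E_0$ of inner pairs, $A_0=A\cap\delta$, $r$, and the set Σ of all $\sigma<\delta$ occurring as first coordinates in $E$. Take its η, $S^*$ and $V^*$.

Let $S'\in\mathcal S$ bound $S\cup S^*\cup\{\eta,\delta\}$. We show that, for sufficiently large $N$, every $(S',N)$-word $c$ from $V^*$ $d$-wins $P$. Fix $c$ and a list of promises. None of the lower bounds on $N$ used below depends on $c$ or on the list.

**Step 1: outer promises.** For each outer pair and each μ-block $K$ meeting $c$, assign distinct cells in $K$ to the listed promises with that pair. Move each letter in the cell assigned to $(\sigma,\lambda,w)$ into $w$ whenever its interval meets $w$.

By Lemma 8 these moves do not conflict, and the resulting word $\tilde c$ satisfies $\tilde c\preceq_A c$. It obeys the outer promises. It is still an $(S',N)$-word from $V^*$, because $w\subseteq U_\lambda\subseteq^*U_\delta\subseteq^*V^*$.

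**Step 2: deciding $\dot g$.** Consider the δ-blocks $J$ containing a plain point of $\tilde c$. Since $\delta\in S'(N)$, the recursive decomposition of $\tilde c$ gives an $(S'\cap\delta,m)$-word lying in each such $J$, with $m\ge N$. By Lemma 1 it contains an $(S^*\cup\{\eta\},1)$-word $c_0^J\cup c_1^J$. Let $k_J$ and $k_J^*$ be the first and last points of this word.

Go through these blocks from left to right, building a run. On reaching $J$, the run is below $k_J$ and ends at some $q$. By Lemma 9, $c_1^J$ $d_{k_J}$-wins $P(q,k_J)$. Choose $t_J\in P(q,k_J)$ that obeys the inner promises and satisfies $t_J\preceq_{A^+_{k_J}}c_1^J$. The extended run is below $k_J^*$, so its last condition forces
$$\dot g(h(k_J))\le g^*(k_J^*)\le\max I_\eta(k_J^*)\le\max J.\tag{2}$$
Put $t=\bigcup_J t_J$.

**Step 3: $t\in P$.** By (2), the last condition forces $[k_J,h(k_J)]\subseteq J\cap G_\delta(\dot g)$ for each $J$. An $(S\cap\delta,\min J)$-word lies in this interval, by the choice of $h$ and Lemma 1. By Lemma 2 there is an $(S,n)$-word from the plain points of $\tilde c$. Lemma 3 now gives $t\in P$.

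**Step 4: $t$ meets the demand.** Step 2 does not move ζ-block letters with $\zeta\in A\cap\delta$. The letters of $t$ lie in η-blocks, so their intervals are not ζ-blocks for $\zeta\in A\setminus\delta$. Thus $t\preceq_A c$.

Far out, δ-blocks are unions of μ-blocks for each inner pair. So $t$ obeys the inner promises.

Finally, suppose a letter of $t_J$ has its interval $I\in\Pi^\sigma_j$ in a cell of an outer pair $(\sigma,\lambda)$. Since $I\subseteq J$ is far out, (1) and (L) exclude $\sigma>\delta$. Cofinality excludes $\sigma=\delta$. Hence $\sigma\in\Sigma$. By (1),
$$j<u_\lambda(\min I)\le\min J\le k_J.$$
So $\eta^\sigma_j\in A^+_{k_J}$, and Step 2 did not move this letter. It is a letter of $\tilde c$. Therefore $t$ also obeys the outer promises. ∎

## 5. The model

We define a finite support ccc iteration of length $\omega_3$, with intermediate models $M_\alpha$. It produces a $\subseteq^*$-decreasing sequence of rich sets $W_\alpha\in M_{\alpha+1}$, starting with $W_0=\omega$. All iterands have size at most $\aleph_2$, so $\mathfrak c=\aleph_2$ in $M_\alpha$ for $\alpha<\omega_3$.

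- At successor stages, shrink the previous set by Lemma 5 or Lemma 6, treating one function or one colouring. Arrange that every function and colouring in $M_\beta$ is treated before stage $\beta+\omega_2$.
- At limits of cofinality at most $\omega_1$, add a pseudo-intersection of a cofinal subsequence of length at most $\omega_1$ by Mathias–Prikry forcing. Using a filter base, this poset has size at most $\aleph_1$. The generic set is rich, since every set in the filter is rich.
- At a stage γ of cofinality $\omega_2$, the earlier sets generate a good filter $\mathcal V_\gamma$ in $M_\gamma$. Choose an increasing cofinal sequence $(\alpha^\gamma_\lambda)_{\lambda<\omega_2}$ in γ, and put $U^\gamma_\lambda=W_{\alpha^\gamma_\lambda}$. Force with $\mathbb Q$, obtaining $\mathbf x^\gamma$, $W_\gamma$ and the sets $X^\gamma_\eta$.

By Lemma 7 and Proposition 12, (T) holds at every stage, so the construction continues.

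We now work in the final model. There $\mathfrak c=\aleph_3$, and the $W_\alpha$ generate a good ultrafilter $\mathcal V$ with $\mathcal V\cap M_\gamma=\mathcal V_\gamma$. "Most $k$" means all $k$ in some member of $\mathcal V$. Call $B\subseteq\omega$ *ρ-near* if $B\cap I_\rho(k)\ne\emptyset$ for most $k$. Such a set is infinite and is $\rho'$-near for all $\rho'>\rho$. If a finite union is ρ-near, so is one of its parts.

**Lemma 13.**

1. *If $V_n\in\mathcal V$ for all $n$, then for all sufficiently large λ, most $k$ belong to $\bigcap_{n\le u_\lambda(k)}V_n$.*
2. *An infinite set $N$ is ρ-near for all sufficiently large ρ. For all sufficiently large limit λ and most $k$, it meets $[u_{\rho+1}(k),u_\rho(k))$ for every $\rho\in L_\lambda(I_{\lambda+\omega}(k))$.*

*Proof.* Fix $V\in\mathcal V$, $S\in\mathcal S$ and $\mu<\omega_2$. We first show that, for most $k$,
$$V\cap[u_{\rho+1}(k),u_\rho(k))\ne\emptyset\quad\text{for all }\rho\in\bigl(S(u_{\mu+1}(k))\cap\mu\bigr)\cup\{\mu\}.\tag{3}$$
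If $k$ is the last point of an $(S',n)$-word and $\rho\in S'(n)$, the word has a point in $[u_{\rho+1}(k),u_\rho(k))$. For the top level this is the point of $c_0$, and for lower levels we use induction in the last piece.

Suppose (3) fails throughout some $V'\subseteq V$ in $\mathcal V$. Take an $((S\cap\mu)\cup\{\mu\},1)$-word from $V'$, with last point $k$. Its last piece has parameter at least $u_{\mu+1}(k)$. So $k$ satisfies (3), a contradiction.

(1) Choose $V\in\mathcal V$ and an increasing $g$ with $V\setminus g(n)\subseteq V_n$ for all $n$. Choose δ with $G_\delta(g)\in\mathcal V$. By (3), for most $k$ there is $k'\in G_\delta(g)\cap[u_{\delta+1}(k),u_\delta(k))$. Hence, if $\lambda>\delta$, most $k$ satisfy $g(u_\lambda(k))\le g(k')<k$.

(2) Let $g$ enumerate $N$, and choose δ with $G_\delta(g)\in\mathcal V$. Every δ-block meeting $G_\delta(g)$ meets $N$, so $N$ is δ-near. For limit $\lambda\ge\delta$, apply (3) to $G_\delta(g)$, $S^\lambda$ and $\lambda+\omega$. Far out, the intervals in question are unions of δ-blocks. ∎

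## 6. Independent families

Call $w\subseteq\omega$ *$(\sigma,\lambda)$-thick* if, for most $k$, there is $n\le u_\lambda(k)$ with $w\cap I_{\eta^\sigma_n}(k)\ne\emptyset$. Thick sets are nonempty. Members of $\mathcal V$ are thick for every pair.

**Lemma 14.** *Let $\gamma<\omega_3$ have cofinality $\omega_2$. Fix σ and write $\eta_n=\eta^\sigma_n$. Suppose $B\cap X^\gamma_{\eta_n}$ is $\eta_{n+1}$-near for infinitely many $n$. Then the following holds for all sufficiently large limit λ. If $w\in M_\gamma$ is $(\sigma,\lambda+\omega)$-thick and $w\subseteq^*U^\gamma_\lambda$, then $w\cap B$ is $(\sigma,\lambda)$-thick.*

*Proof.* Let $N$ be the infinite set of such $n$. Choose $V_n\in\mathcal V$ so that each $k\in V_n$ satisfies:

- $I_\sigma(k)$ is a union of $\eta_j$-blocks for each $j\le n+1$, and these partitions of it become coarser as $j$ increases;
- all $\eta_n$-blocks in $I_\sigma(k)$ belong to $\Pi^\sigma_n$;
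- if $n\in N$, then $B\cap X^\gamma_{\eta_n}$ meets $I_{\eta_{n+1}}(k)$.

Let $\lambda\ge\sigma$ be a limit ordinal large enough for Lemma 13, applied to $(V_n)$ and $N$. This choice does not depend on $w$. Put $\mu=\lambda+\omega$. Given $w$, the set
$$V=\{y:\ w\cap I_{\eta_j}(y)\ne\emptyset\text{ for some }j\le u_\mu(y)\}$$
belongs to $\mathcal V\cap M_\gamma=\mathcal V_\gamma$.

The following argument applies to most $k$. Put $K=I_\mu(k)$. By Lemma 11(2), $\mathbf x^\gamma$ obeys $(\sigma,\lambda,w\cap U^\gamma_\lambda)$ at $K$, with some witness $\rho\in L_\lambda(K)$. By Lemma 13(2), choose
$$n\in N\cap[u_{\rho+1}(k),u_\rho(k)).$$
Then $\min K\le n<u_\lambda(k)$, so $k\in V_n$. Hence there is a letter $(k',I)\in\mathbf x^\gamma$ with $k'\in B\cap I_{\eta_{n+1}}(k)$ and $I\in\Pi^\sigma_n$. Since $I\subseteq I_\sigma(k)\subseteq I_\lambda(k)$, we have $I\in C_{\sigma,\lambda}(K,\rho)$.

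By Lemma 11(1), $I$ contains some $y\in V$. As $u_\mu(y)=\min K\le n$, the set $w$ meets $I_{\eta_j}(y)\subseteq I$ for some $j\le n$. Far out, $w$ agrees with $w\cap U^\gamma_\lambda$, so obedience gives $k'\in w$.

Thus $w\cap B$ meets $I_{\eta_{n+1}}(k)$, and $n+1\le u_\lambda(k)$. ∎

**Proof of Theorem A.** Let $Y$ be an infinite compact Hausdorff space without nontrivial convergent sequences. Fix distinct points $z_k\in Y$, for $k<\omega$.

*Choosing one function for each stage.* Fix $\gamma<\omega_3$ of cofinality $\omega_2$. Let $F(\eta,\rho)$ be the set of $y\in Y$ such that $\{k\in X^\gamma_\eta:z_k\in O\}$ is ρ-near for every neighbourhood $O$ of $y$.

We claim that $F(\eta,\rho)$ is infinite for all ρ above some $\varphi(\eta)<\omega_2$. The sequence $(z_k)_{k\in X^\gamma_\eta}$ has no convergent subsequence, so it has infinitely many cluster points. Hence there are infinite sets $A_i\subseteq X^\gamma_\eta$, $i<\omega$, such that the sets $\{z_k:k\in A_i\}$ have pairwise disjoint closures. For large ρ every $A_i$ is ρ-near. By compactness and the finite-union property of near sets, each of these closures meets $F(\eta,\rho)$. This proves the claim.

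By club guessing, choose σ with $\varphi(\eta^\sigma_n)<\eta^\sigma_{n+1}$ for all $n$. Pick distinct points $y_n\in F(\eta^\sigma_n,\eta^\sigma_{n+1})$. This sequence does not converge, so it has two cluster points. Take a continuous $f_\gamma:Y\to[0,1]$ equal to 0 on a neighbourhood of one and to 1 on a neighbourhood of the other. Both sets
$$B^i_\gamma=\{k:f_\gamma(z_k)=i\},\qquad i=0,1,$$
satisfy the hypothesis of Lemma 14. Put $\sigma_\gamma=\sigma$. Choose a limit $\lambda_\gamma<\omega_2$ such that the conclusion holds for both sets and all limit $\lambda\ge\lambda_\gamma$.

*Pressing down.* By Fodor's lemma there is a stationary set of γ on which $\sigma_\gamma=\sigma$, $\lambda_\gamma=\lambda$ and $\alpha^\gamma_{\lambda+\omega^2}=\alpha$ are constant. Thin it to a set $Z$ of size $\aleph_3$ such that $B^0_\gamma,B^1_\gamma\in M_{\gamma'}$ whenever $\gamma<\gamma'$ belong to $Z$. For $\gamma\in Z$ we have $W_\alpha\in M_\gamma$, and $W_\alpha\subseteq^*U^\gamma_{\lambda+\omega\cdot j}$ for all $j<\omega$.

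Take $\gamma_1<\dots<\gamma_m$ in $Z$ and $i_1,\dots,i_m\in\{0,1\}$. The set $W_\alpha$ is $(\sigma,\lambda+\omega\cdot m)$-thick. By Lemma 14 and induction on $l\le m$,
$$W_\alpha\cap B^{i_1}_{\gamma_1}\cap\dots\cap B^{i_l}_{\gamma_l}\quad\text{is }(\sigma,\lambda+\omega\cdot(m-l))\text{-thick}.$$
In particular, the last intersection is nonempty. So the functions $f_\gamma$, $\gamma\in Z$, are independent. By compactness, the image of $(f_\gamma)_{\gamma\in Z}:Y\to[0,1]^Z$ contains $\{0,1\}^Z$.

Since $|Z|=\mathfrak c$, this cube contains a copy of βω. Choose a preimage in $Y$ of each isolated point of that copy. The closure of these preimages is a compactification of ω that maps onto βω by an extension of the identity. It is therefore homeomorphic to βω. ∎

## 7. Haydon's problem

We use two results from [GM].

- βω is not WRN. This is Theorem 10.1 there, with a proof by Todorčević; it also follows from work of Talagrand.
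- A compactum is WRN if its points are separated by a bounded family of continuous functions containing no independent sequence (Theorems 2.12 and 3.12).

Closed subspaces of WRN compacta are WRN, so the first result gives the second assertion of Theorem B.

Now assume CH. We use a tree construction in the style of Fedorchuk and of Koszmider's T-algebras (see [DP]), and verify the countable projection criterion for it. List all ω-sequences of countable ordinals as $(\beta^\alpha_n)_n$, for $\alpha<\omega_1$, each occurring unboundedly often.

For $t\in2^\alpha$ with $\alpha<\omega_1$, and $x\in2^{\omega_1}$, let $\Delta(x,t)$ be the first coordinate at which they differ, or α if $t\subseteq x$. We recursively choose $H_t\subseteq\alpha$ and put
$$a_t=\{x:\Delta(x,t)\in H_t\}\cup\{x:t^\frown1\subseteq x\}.$$

For $\beta<\alpha$, membership of $x$ in $a_{t\restriction\beta}$ depends only on $\Delta(x,t)$. So these sets and their complements induce a topology $\tau_t$ on $\alpha+1$. Choose $H_t$ relatively clopen in the subspace α. Then every $\tau_t$ is compact Hausdorff: a successor step splits the top point in two, and a limit step is an inverse limit under the maps $\xi\mapsto\min(\xi,\beta)$.

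If the $\beta^\alpha_n$ are below α and converge to α in $\tau_t$, choose $H_t$ to contain infinitely many terms and omit infinitely many. This is possible because the subspace α is a countable disjoint union of compact open sets, each containing finitely many terms.

Let $Y$ be $2^{\omega_1}$ with the Hausdorff topology generated by the $a_t$ and their complements.

*$Y$ is compact.* Given an ultrafilter $\mathcal U$ on $Y$, define $x$ recursively by $x(\alpha)=1$ if and only if $a_{x\restriction\alpha}\in\mathcal U$. Then $\lim_{\mathcal U}\Delta(\cdot,t)=\Delta(x,t)$ whenever all proper initial segments of $t$ are initial segments of $x$. For any other $t$, the same equality follows by truncating at $\Delta(x,t)+1$. Hence $\mathcal U$ converges to $x$.

*$Y$ has no nontrivial convergent sequence.* Suppose $x_n\to x$ with $x_n\ne x$. Let $\beta_n$ be the first coordinate at which $x_n$ and $x$ differ. Choose $\alpha>\sup_n\beta_n$ at which this sequence is listed. Then $\beta_n\to\alpha$ in $\tau_{x\restriction\alpha}$. So the clopen set $a_{x\restriction\alpha}$ splits the sequence $(x_n)$, a contradiction.

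*$Y$ is WRN.* Given distinct $t_n$, pass to a subsequence converging pointwise to some $t_\infty\in2^{<\omega_1}$, treating "undefined" as a third value. This is possible because only countably many coordinates occur.

For $x\in Y$ put $\xi=\sup_n\Delta(x,t_n)$. Then $x\restriction\xi$ is an initial segment of some $t_n$ or of $t_\infty$. Moreover, $x\restriction(\xi+1)$ determines $\{n:x\in a_{t_n}\}$. So the projection of $Y$ to these coordinates is countable.

An independent sequence of clopen sets in a compact space has full projection along every subsequence. Hence the indicators of the $a_t$ form a separating family with no independent sequence, and $Y$ is WRN. This proves Theorem B. ∎
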